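\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mlemma}[theorem]{Main Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ZF}{\mathrm{ZF}}
\newcommand{\ZFC}{\mathrm{ZFC}}
\newcommand{\ACA}{\mathrm{ACA}_0}
\newcommand{\WO}{\mathrm{WO}}
\newcommand{\LS}{(\mathrm{L})}
\newcommand{\crit}{\operatorname{crit}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\App}{\mathrm{App}}
\newcommand{\cp}{\mathrm{cr}}
\newcommand{\bx}{\mathrm{bx}}
\newcommand{\res}{{\upharpoonright}}
\newcommand{\ein}{\mathrel{\varepsilon}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\bP}{\mathbb P}

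\title{Proof Theory for Theories of Embeddings:\\ Iterated Rank-into-Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an ordinal analysis of the extensions of $\ZFC$ which assert the existence of iterable elementary embeddings $V_\lambda\to V_\lambda$. Their proof-theoretic ordinals are direct limits of finite linear orders read off from the Laver tables. The associated well-ordering principle is equivalent to the existence of $\omega$-models of these theories.
\end{abstract}

\section{Prelude}

In the consistency proofs of Gentzen \cite{Gentzen} and Takeuti \cite{Takeuti}, a finite object is rewritten step by step while a notation attached to it decreases. Arai \cite{AraiIII} carried this out for $\Pi_N$-reflection. The aim behind such work is to describe the following ordinal, for set theories as strong as possible, by notations which have a mathematical meaning of their own.

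\begin{definition}
The \emph{proof-theoretic ordinal} $|T|$ of a $\Pi^1_1$-sound theory $T$ is the supremum of the order types of the recursive linear orders $\prec$ with $T\vdash\WO(\prec)$.
\end{definition}

To our knowledge, the published ordinal analyses end at second order arithmetic. Rathjen \cite{RathjenPi12} treated parameter-free $\Pi^1_2$-comprehension and Arai \cite{AraiColl} treated $\Pi_N$-collection; see also Towsner \cite{Towsner}. The bounds for $\ZF$ in \cite{AraiZF} are not recursive. In this paper we determine the ordinals of theories of rank-into-rank embeddings, which lie near the top of the large cardinal hierarchy.

The theories and the notations come from one construction. Suppose we are given linear orders $K_0,K_1,\dots$ and increasing maps $f_r:K_n\to K_{n+1}$ $(r\le n)$ such that $f_r\circ f_t=f_{t+1}\circ f_r$ for $r\le t$. Let $X$ be a linear order. To each finite $s\subseteq X$ attach a copy of $K_{|s|}$. When $s'$ is $s$ together with one new point, and $r$ elements of $s$ lie below that point, map the copy for $s$ into the copy for $s'$ by $f_r$. These maps commute. We call their direct limit the \emph{limit along $X$}.

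\smallskip
\emph{The theories.} A \emph{rank-into-rank embedding} is a nontrivial elementary $e:V_\lambda\to V_\lambda$, where $\lambda$ is the supremum of the critical sequence $\lambda_0=\crit e$, $\lambda_{n+1}=e(\lambda_n)$. With $e\cdot k=\bigcup_{\alpha<\lambda}e(k\cap V_\alpha)$, its \emph{right powers} are $e_0=e$ and $e_{r+1}=e\cdot e_r$. Let $\ell_e(X)$ be the limit along $X$ of the ordinals $\lambda_n$ under the maps $e_r$, and put
\[
I(X)\ :\Leftrightarrow\ \text{$\ell_e(X)$ is well-founded for some rank-into-rank embedding $e$.}
\]
For an ordinal $\alpha$, the order $\ell_e(\alpha)$ consists of the ordinals of the $\alpha$-th iterate of $(V_\lambda,e)$ below the $\alpha$-th critical point. Thus $I(\omega)$ is the axiom I3, and $I(\alpha+\omega)$ says that some embedding has a well-founded $\alpha$-th iterate. This is the iterability hierarchy of \cite{AD}. All its levels follow from the axiom I2.

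\smallskip
\emph{The notations.} The Laver table $A_n$ is the set $\{1,\dots,2^n\}$ with the unique operation satisfying $a(bc)=(ab)(ac)$ and $p\cdot1\equiv p+1\pmod{2^n}$. Consider the terms $j_0=1$, $j_{r+1}=1\cdot j_r$. Let $\kappa_r$ be the largest $n$ such that $j_r=2^n$ in $A_n$. Let $j_r(k)$ be the largest $n$ such that the row of $j_r$ in $A_n$ has period at most $2^k$. These numbers exist by the $\Pi^0_2$-sentence
\[
\LS\qquad\text{the period of the first row of $A_n$ tends to infinity with $n$,}
\]
which Laver and Steel derived from I3 \cite{Laver}. Let $\ell(X)$ be the limit along $X$ of the finite orders $\{0,\dots,\kappa_n-1\}$ under the maps $j_r$. A notation is thus a finite subset of $X$ together with a natural number, and comparison is recursive in $X$. For example, $\ell(\omega+\omega)$ is the direct limit of
\[
\omega\xrightarrow{\ j_0\ }\omega\xrightarrow{\ j_1\ }\omega\xrightarrow{\ j_2\ }\cdots .
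\]

Our basic result is an upper bound theorem. In it $X$ ranges over well-orders of sets of natural numbers of nonzero limit type.

\begin{theorem}\label{th:cons}
Let $\varphi(X,Z)$ be a $\Pi^1_1$-formula and $m\in\omega$. If
\[
\ZFC\vdash\forall X\,\forall Z\,[\,I(X+m)\to\varphi(X,Z)\,],
\]
then there is an $N\in\omega$ such that
\[
\ACA+\LS\vdash\forall X\,\forall Z\,[\,\WO(\ell(X+N))\to\varphi(X,Z)\,].
\]
\end{theorem}

Given a recursive well-order of type $\alpha$, let $T_\alpha$ be $\ZFC$ together with one axiom for each of its proper initial segments $X$, saying that $X$ is linear and $I(X)$ holds.

\begin{theorem}\label{th:ord}
Let $\alpha>\omega$ be a recursive limit ordinal. Assume that $\LS$ holds and $\ell(\alpha)$ is well-founded, as is the case if the axioms of $T_\alpha$ are true. Then $T_\alpha$ is $\Pi^1_1$-sound, and
\[
|T_\alpha|=\text{the order type of }\ell(\alpha).
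\]
\end{theorem}

In particular the direct limit displayed above is exactly the ordinal of $T_{\omega+\omega}$. Its proper initial segments already bound the ordinals of $\ZFC$ and of $\ZFC+\mathrm{I3}$. The functor $\ell$ also yields a well-ordering principle in the sense of \cite{RathjenWOP}.

\begin{theorem}\label{th:wop}
The following are equivalent over $\ACA$.
\begin{enumerate}
\item $\LS$ holds, and $\ell(X)$ is a well-order for every well-order $X$.
\item For every well-order $X$ and every set $Z$ there is a countable coded $\omega$-model of $\ZFC+I(X)$ which contains $X$ and $Z$.
\end{enumerate}
\end{theorem}

We do not locate $|\ZFC|$ or $|\ZFC+\mathrm{I3}|$ exactly inside $\ell(\omega+\omega)$, and the analysis does not reach I2.

The closest earlier results on Laver tables concern the growth of $r\mapsto\kappa_r$. Dougherty \cite{Dou} and Dougherty--Jech \cite{DJ} showed that $\LS$ is unprovable in primitive recursive arithmetic, and Qi \cite{Qi} showed that it is unprovable in Peano arithmetic. Qi also obtains from the tables a computable function whose totality he derives from I2. We claim no priority for the idea of iterating the tables.

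Several tools are borrowed. Shift-invariant kernels of directed graphs are H.~Friedman's device for obtaining large cardinal strength \cite{FriedmanFOM}, and the extensional quotient in Section~\ref{sec:K} follows \cite{Friedman73}. The backtracking in Section~\ref{sec:main} resembles Coquand's \cite{Coquand}, and the way it is measured was suggested by the enlargements of Martin and Steel \cite{MS}. Lemma~\ref{lem:refl} is the usual tree argument, cf.\ \cite{AD}. Lemma~\ref{lem:AC} is a variant of Woodin's method of forcing choice, cf.\ \cite[Section 6.3]{Goldberg}, with master conditions as in \cite{Hamkins}.

Section~\ref{sec:preview} is a preview. In Section~\ref{sec:T} we remove the axiom of choice from the theories. In Section~\ref{sec:ell} we set up the algebra behind $\ell(X)$. In Section~\ref{sec:K} we reduce set theory to a universal theory $K$, state the Main Lemma~\ref{ml}, and deduce the three theorems from it. Section~\ref{sec:main} proves the Main Lemma by transfinite induction along $\ell(1+X+N)$.

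\medskip\noindent
\textbf{General conventions.} The letters $s,w$, when used as indices, denote finite subsets of $X$. If $X$ is an infinite well-order, $\xi_1<\xi_2<\cdots$ are its first $\omega$ elements. Suborders inherit $I(X)$. The order $X$ embeds into $\ell_e(X)$, by sending $\xi$ to the point $\lambda_0$ in the copy for $\{\xi\}$.

\section{A preview of the analysis}\label{sec:preview}

Let $R$ be a directed graph whose edges lower a rank. A \emph{kernel} of $R$ is a set $S$ such that $v\in S$ exactly when no edge leads from $v$ into $S$. For a suitable $R$, a kernel is a truth definition for a ramified hierarchy. If the kernel is invariant under some embeddings of the graph, these become elementary embeddings of the hierarchy. Power set and collection then follow from elementarity.

By Herbrand's theorem it suffices to answer finitely many queries ``is $v$ in $S$?'' without conflict. We answer yes by default and store the current position. If an edge later turns up from $v$ to a vertex which has been put into $S$, we resume the stored position with that vertex as a counterexample. The edge may appear only after embeddings have been applied to both vertices. The stored positions must then be moved as well, so ranks do not decrease along the process.

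Termination is measured by an ordinal attached to each position, its \emph{top}. A position carries an increasing map $d$, its \emph{scale}, with relevant values below the top. The position stored for $v$ has top at most $d(|v|)$, so resuming it lowers the top. It can take over everything stored for smaller ranks, since its own scale is an image of $d$ below $|v|$.

In a model of set theory one would make a stored position small by taking a Skolem hull. The Laver tables have no such downward reflection. We require instead that each rank $y$ in use be \emph{good}: a certain embedding places a copy of the position just under $d(y)$. This requirement is arranged so that it also passes to a resumed position (Lemma~\ref{lem:transfer}).

\section{The theories for iterable embeddings}\label{sec:T}

\begin{lemma}\label{lem:Z}
Let $M$ satisfy extensionality, foundation and $\Delta_0$-separation, and let $e:M\to M$ be $\Delta_0$-elementary. Let $H_0\in M$ be a nonempty transitive set whose members are fixed by $e$. Suppose that every element of $M$ belongs to some $H_n=e^n(H_0)$. Then $M\models\ZF$, the map $e$ is elementary, $H_n\prec M$, and $H_0=V_{\crit e}$.
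\end{lemma}

\begin{proof}
Since $e$ preserves relativized formulas and is the identity on $H_0$, we have $H_0\prec H_1$. Absoluteness of a given formula between two sets is a $\Delta_0$-property of these sets. Hence $H_n\prec H_{n+1}$ for all $n$, so $H_n\prec M$ and $e$ is elementary. Separation follows by relativization.

Every fixed point $x$ of $e$ lies in $H_0$, because $x\in H_{n+1}=e(H_n)$ implies $x\in H_n$. If $b\subseteq a\in H_0$, then $e(b)\subseteq a$ has the same members as $b$, so $b\in H_0$. Thus, for parameters in $H_0$, the set $H_0$ is a bound of the kind demanded by pairing, union, power set and collection. As $H_0\prec M$, these axioms hold for all parameters. The set $H_0$ is inductive.

Being a transitive elementary submodel, $H_0$ is some $V_\mu$. Finally $e(\mu)\ne\mu$, since otherwise $H_0$ would be a fixed point and so a member of itself.
\end{proof}

Call $(N,e)$ a \emph{whole pair} if $N$ is a transitive model of $\ZFC$, the map $e:N\to N$ is elementary with a cofinal critical sequence $(\lambda_n)$, and $e\res x\in N$ for all $x\in N$. Right powers and $\ell_e(X)$ are defined for whole pairs as before. In the next two lemmas $X$ is as in Theorem~\ref{th:cons}.

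\begin{lemma}[$\ZF$]\label{lem:refl}
Let $(N,e)$ be a whole pair with $X\in N$, and let $\ell_e(X+m+1)$ be well-founded. Then there is a transitive model $Q\supseteq N$ of $\ZFC+I(X+m)$.
\end{lemma}

\begin{proof}
Form the limit along $X$ of copies of $N$ under the $e_r$, with limit maps $\iota_s$. Let $Q$ be its rank initial segment of height $\iota_\emptyset(\lambda_{m+1})$. Then $Q\models\ZFC$, and its ordinals form $\ell_e(X+m+1)$. So we may take $Q$ to be transitive.

If $w\supseteq\{\xi_1,\dots,\xi_n\}$, every further insertion is by an $e_r$ with $r\ge n$. Therefore $\iota_w$ is the identity on $V^N_{\lambda_n}$, and $N$ is a rank initial segment of $Q$. Put $\eta=\iota_\emptyset(\lambda_m)$ and
\[
\pi_s=\iota_s\res\lambda_{|s|+m}:\lambda_{|s|+m}\to\eta .
\]
For large $w$, write $\iota_s=\iota_w\circ p$ with $p$ a composition of right powers. Then $\pi_s=\iota_w(p\res\lambda_{|s|+m})\in Q$.

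In $Q$ consider the following tree, ordered by extension. A node of length $n$ consists of:
\begin{itemize}
\item ordinals $\mu_0<\dots<\mu_{n+1}<\eta$ and an elementary $k:V_{\mu_n}\to V_{\mu_{n+1}}$, with critical point $\mu_0$ and $k(\mu_i)=\mu_{i+1}$ for $i<n$;
\item increasing maps $\mu_{|s|+m}\to\eta$, one for each $s\subseteq X\cap\{0,\dots,n\}$ with $|s|+m<n$, which commute with the insertion maps $k_r$.
\end{itemize}
Here $k$ determines its right powers $k_r$ on $V_{\mu_{n-1}}$. The restrictions of $e$ and the maps $\pi_s$ give an infinite branch. So the tree has no rank function in $Q$, and hence has a branch in $Q$. By Lemma~\ref{lem:Z} such a branch yields a rank-into-rank embedding $k$ of $Q$, together with an embedding of $\ell_k(X+m)$ into $\eta$.
\end{proof}

\begin{lemma}[$\ZF$]\label{lem:AC}
Let $e:V_\lambda\to V_\lambda$ be a rank-into-rank embedding. In some set-generic extension there is a whole pair $(N,e^+)$ with $V_\lambda\subseteq N$ and $\ell_{e^+}(X')=\ell_e(X')$ for all linear orders $X'$.
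\end{lemma}

\begin{proof}
By Lemma~\ref{lem:Z}, $V_{\lambda_n}\prec V_\lambda\models\ZF$. Call $\delta>\omega$ \emph{inaccessible} if no function on an element of $V_\delta$ is cofinal in $\delta$. A function from an element of $V_{\lambda_0}$ into $\lambda_0$ is fixed by $e$, so it lies in $V_{\lambda_0}$. Thus every $\lambda_n$ is inaccessible, and by elementarity it is a limit of inaccessibles.

\emph{The forcing.} We define $\bP_\alpha$ for $\alpha\le\lambda$ by recursion. For $\beta<\lambda$ let $\theta_\beta$ be the least inaccessible with $\beta,\bP_\beta\in V_{\theta_\beta}$. A condition in $\bP_\alpha$ is a function $p$ with $\dom p\subseteq\alpha$ such that:
\begin{itemize}
\item $\dom p\cap\delta$ is bounded in $\delta$ for each inaccessible $\delta\le\alpha$;
\item for $\beta\in\dom p$ we have $p\res\beta\in\bP_\beta$, and $p(\beta)\subseteq(\eta\times V_\beta)\times\bP_\beta$ for some $\eta<\theta_\beta$;
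\item regarding $p(\beta)$ as a name for a subset of $\eta\times V_\beta$, the condition $p\res\beta$ forces that it is a partial function.
\end{itemize}
Put $p'\le p$ if $\dom p'\supseteq\dom p$ and $p'\res\beta\Vdash p(\beta)\subseteq p'(\beta)$ for all $\beta\in\dom p$. Each $\bP_\beta$ is a complete suborder of the later ones. By density, stage $\beta$ adds a map from a subset of $\theta_\beta$ onto the ground model $V_\beta$. By elementarity $\bP_{\lambda_n}\subseteq V_{\lambda_n}$ and $e(\bP_{\lambda_n})=\bP_{\lambda_{n+1}}$.

\emph{A master condition.} We define $q$. For $n\ge1$ and $\lambda_n\le\beta<\lambda_{n+1}$, put $\beta\in\dom q$ if $\beta\in\dom e(p)$ for some $p\in\bP_{\lambda_n}$. Let $q(\beta)$ consist of the pairs $(z,r)$ with $r\in\bP_\beta$ such that $r\le p$ and $r\le r'$, for some such $p$ and some $(z,r')\in e(p)(\beta)$. So $q(\beta)$ names the union of the $e(p)(\beta)$ for $p$ in the generic filter on $\bP_{\lambda_n}$. We show by induction on $\alpha\le\lambda$ that $q\res\alpha\in\bP_\alpha$ and
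\begin{equation}\label{eq:master}
p\in\textstyle\bigcup_n\bP_{\lambda_n},\quad r\le q\res\alpha,\quad r\le p\res\alpha\quad\Longrightarrow\quad r\le e(p)\res\alpha .
\end{equation}
The two boundedness requirements hold because $\bP_{\lambda_n}\in V_\delta$ for every inaccessible $\delta>\lambda_n$. Let $\beta\in\dom q\cap\alpha$ with $\lambda_n\le\beta<\lambda_{n+1}$, and let $G\ni q\res\beta$ be generic for $\bP_\beta$. By \eqref{eq:master} at $\beta$, we have $e(p)\res\beta\in G$ for all $p\in G\cap\bP_{\lambda_n}$. Hence the values of the names $e(p)(\beta)$ form a directed family of functions, and their union is a function. So $q\res\alpha$ is a condition.

For \eqref{eq:master} at $\alpha$, note that $e(p)\res\lambda_1=p\res\lambda_0$. For $\beta\in\dom e(p)\cap\alpha$ with $\lambda_n\le\beta<\lambda_{n+1}$ and $n\ge1$, the condition $r\res\beta\le p\res\lambda_n$ forces
\[
e(p)(\beta)=e(p\res\lambda_n)(\beta)\subseteq q(\beta)\subseteq r(\beta).
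\]

\emph{The pair.} Let $G\ni q$ be generic for $\bP_\lambda$, and put $G_n=G\cap\bP_{\lambda_n}$. By \eqref{eq:master}, $e[G_n]\subseteq G_{n+1}$. So $e$ lifts coherently to elementary maps $V_\lambda[G_n]\to V_\lambda[G_{n+1}]$. Their union $e^+$ is $\Delta_0$-elementary on $N=\bigcup_nV_\lambda[G_n]$.

Let $H_n$ be the set of values of the $\bP_{\lambda_n}$-names in $V_{\lambda_n}$. These sets satisfy the hypotheses of Lemma~\ref{lem:Z}, so $N\models\ZF$ and $e^+$ is elementary. The model $V_\lambda[G_{n+1}]$ contains $e^+\res H_n$, and it contains a well-order of $H_n$ by stage $\lambda_n$. So $(N,e^+)$ is a whole pair. Finally $e^+_r\res\lambda=e_r\res\lambda$ by induction on $r$, because $e^+(e_r\res\alpha)=e(e_r\res\alpha)$.
\end{proof}

\begin{corollary}\label{cor:ZF}
Under the hypothesis of Theorem~\ref{th:cons},
\[
\ZF\vdash\forall X\,\forall Z\,[\,I(X+m+1)\to\varphi(X,Z)\,].
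\]
\end{corollary}

\begin{proof}
By the two lemmas, a generic extension has a transitive model of $\ZFC+I(X+m)$ containing all reals of the ground model. In particular it would contain a counterexample to $\varphi(X,Z)$ if there were one.
\end{proof}

\section{The system $\ell(X)$ of ordinal notations}\label{sec:ell}

We recall the following from \cite[Sections 3 and 4]{DJ}. Reduction modulo $2^n$ is a homomorphism $A_{n+1}\to A_n$, and $2^n$ is a left identity of $A_n$. The row of each $p\in A_n$ is periodic, its period is a power of $2$, and within one period it increases strictly up to $2^n$. For $p<2^n$ it starts at $p+1$. On passing from $A_n$ to $A_{n+1}$, the period stays the same or doubles.

Let $A$ be the subalgebra of $\varprojlim A_n$ generated by $j=(1,1,\dots)$. Write $a^{(n)}$ for the component of $a$ in $A_n$, and $\per_n(a)$ for the period of its row. By \cite[Theorem 4.4]{DJ}, primitive recursive arithmetic proves that $\LS$ is equivalent to the freeness of $A$, and also to the existence, for all $a\in A$, of
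\[
\crit a=\max\{n:a^{(n)}=2^n\}.
\]
From now on we assume $\LS$. Put $a(\gamma)=\max\{n:\per_n(a)\le2^\gamma\}$ for $\gamma\in\omega$, and write $a\equiv_\gamma b$ for $a^{(\gamma)}=b^{(\gamma)}$. The next lemma is essentially in \cite{DJ}.

\begin{lemma}\label{lem:alg}
\begin{enumerate}
\item The map $\gamma\mapsto a(\gamma)$ is total and strictly increasing, $a(\gamma)\ge\gamma$, and $\crit a$ is the least point moved.
\item $\crit(ab)=a(\crit b)$ and $(ab)(a(\gamma))=a(b(\gamma))$.
\item $\equiv_\gamma$ is a congruence, finer for larger $\gamma$. Moreover $b\equiv_\gamma c$ iff $ab\equiv_{a(\gamma)}ac$.
\item If $\gamma\le\crit a$, then $ab\equiv_\gamma b$.
\item If $a\equiv_\gamma b$ and $a(\delta)<\gamma$, then $a(\delta)=b(\delta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every $\gamma$ is a critical point, namely that of the product $(\cdots(jj)\cdots)j$ with $2^\gamma$ factors. Now $(ab)^{(n)}=2^n$ iff $\per_n(a)$ divides $b^{(n)}$, that is, iff $\per_n(a)\le2^{\crit b}$. This gives totality and the first half of (2). For the second half take $c$ with $\crit c=\gamma$, and use $(ab)(ac)=a(bc)$.

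Periods at most double, so $\per_{a(\gamma)}(a)=2^\gamma$. This gives strict monotonicity and (3). For $n\le\crit a$ the component $a^{(n)}$ is the left identity, of period $2^n$. For $\gamma=\crit a$ we have $a^{(\gamma+1)}=2^\gamma$, whose period is at most $2^\gamma$. This gives the rest of (1), and (4). Item (5) is immediate from the definition of $a(\delta)$.
\end{proof}

By (2), the critical sequence of $ab$ is the image under $a$ of that of $b$. For the right powers $j_r$ of $j$, induction on $r$ gives $j_rj_t=j_{t+1}$ for $r\le t$. Hence $j_r$ has critical sequence $\kappa_r,\kappa_{r+1},\dots$, and $j_r\circ j_t=j_{t+1}\circ j_r$ on both $A$ and $\omega$. So $\ell(X)$ is well defined.

\begin{lemma}\label{lem:wf}
$\ZFC$ proves that $I(X)$ implies $\LS$ and $\WO(\ell(X))$.
\end{lemma}

\begin{proof}
We use the theorem of Laver and Steel (\cite{Laver}; see also \cite{Dehornoy}). The critical points of the algebra generated by a rank-into-rank embedding $e$ form a sequence $\delta_0<\delta_1<\cdots$ of type $\omega$, and for each term $t$ we have $\crit t(e)\ge\delta_n$ iff $t(1)=2^n$ in $A_n$. It follows that $\LS$ holds, that $\lambda_r=\delta_{\kappa_r}$, and that $e_r(\delta_k)=\delta_{j_r(k)}$. So $\ell(X)$ embeds into $\ell_e(X)$.
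\end{proof}

Fix a linear order $X$ which has no greatest element and begins with $\xi_1<\xi_2<\cdots$. Each $j_r$ is an embedding of the two-sorted structure $(A,\omega)$ into itself. Let $(\cA,\Gamma)$ be the limit along $1+X$ of copies of this structure. Left distributivity and Lemma~\ref{lem:alg} hold in it. Elements of $\Gamma$ will be called \emph{ordinals}, although $\Gamma$ is only assumed to be linear.

For finite $s\subseteq X$, let $\iota_s$ be the limit map of the copy attached to $s$ together with the new least element. Put $d_1=j$ and $d_{i+1}=j_1d_i$. For $i\ge1$ and $\xi\in X$ put
\[
u_i=\iota_\emptyset(\kappa_i),\quad J_i=\iota_\emptyset(j_i),\quad D_i=\iota_\emptyset(d_i),\quad E_s=\iota_s(j_1),\quad\kappa^\xi=\iota_{\{\xi\}}(\kappa_1).
\]
The ordinals below $u_{N+1}$ form $\ell(1+X+N)$. Write $w[t]$ for $w$ without its first $t-1$ elements.

\begin{lemma}\label{lem:frame}
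\begin{enumerate}
\item $J_i$ has critical sequence $u_i,u_{i+1},\dots$, and $D_i$ has critical sequence $\min\Gamma,u_i,u_{i+1},\dots$. Moreover $J_iD_i=D_{i+1}$.
\item The critical sequence of $E_s$ consists of the $\kappa^\xi$ for $\xi\in s$, followed by $u_1,u_2,\dots$. Moreover $E_sD_i=D_{i+1}$.
\item $\iota_w(j_t)=E_{w[t]}$ for $1\le t\le|w|+1$.
\item Let $\xi$ be the $t$-th element of $w'$, let $w=w'\setminus\{\xi\}$, and let $B=E_{w'[t]}$. Then $\crit B=\kappa^\xi$, and $\iota_w(a)=B\cdot\iota_{w'}(a)$ for $a\in A$.
\end{enumerate}
\end{lemma}

\begin{proof}
The claims in (1) about $J_i$ and $D_i$ are clear for $i=1$, and follow in general by applying $J_1$ repeatedly. Inserting points below all points of $s$ is done by $j_1$. So $\iota_{w[t]}=\iota_w\circ j_1^{t-1}$, where the exponent denotes repeated composition. This gives (3). It also shows that $E_s$ acts as $J_1$ on the range of $\iota_\emptyset=\iota_s\circ j_1^{|s|}$. Inserting points above $\min s$ fixes $\kappa_1$, so $\crit E_s=\kappa^{\min s}$ for $s\neq\emptyset$. Together these facts give (2). For (4) use $\iota_w=\iota_{w'}\circ j_t$.
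\end{proof}

Let $P$ be the monoid of finite words over $\cA$, with concatenation written $\circ$. It acts on $\cA$ and on $\Gamma$ by composition. For $g\in P$ we have $g(ab)=(ga)(gb)$, $\crit(ga)=g(\crit a)$ and $g(a(\gamma))=(ga)(g(\gamma))$.

\section{The system $K$}\label{sec:K}

Fix $\varphi$ and $m$. Consider the $\Sigma^1_1$-statement that $X$ is a linear order as in Section~\ref{sec:ell} and $\varphi(X,Z)$ fails. Write it in Kleene normal form as $\exists F\,\forall n\,h^F(n)=0$, where $X$, $Z$ and $n\mapsto\xi_n$ are primitive recursive in $F$. Let $\mathsf B$ be the theory
\[
\ACA+\LS+\forall n\,h^F(n)=0,
\]
with a constant $F$. The definitions in the next subsection are arithmetical in $F$ and are made in $\mathsf B$.

\subsection{Objects}

A \emph{box} $[g,\gamma]$ is the class of a pair $(g,\gamma)\in P\times\Gamma$, where $(g,\gamma)$ and $(g',\gamma)$ are identified if $gE_s\equiv_\gamma g'E_s$ for all $s$. \emph{Objects} are built by a free pairing operation $\la x,y\ra$ from three kinds of atoms: numerals, ordinals and boxes.

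Numerals have empty support. The ordinal $\gamma$ and the box $[g,\gamma]$ have support $\{\gamma\}$. The support of a pair is the union of the supports of its components. The \emph{rank} $|x|$ is $\max\supp x$, or $-\infty$ if the support is empty.

An element $a\in\cA$ fixes numerals, acts on ordinals as before, sends $[g,\gamma]$ to $[a\circ g,a(\gamma)]$, and acts componentwise on pairs. By Lemma~\ref{lem:alg} this action is well defined and injective, and
\begin{gather*}
\supp(ax)=a[\supp x],\qquad a(bx)=(ab)(ax),\qquad |x|<\crit a\Rightarrow ax=x,\\
a\equiv_\gamma b\ \text{ and }\ |ax|<\gamma\ \Rightarrow\ ax=bx .
\end{gather*}

The language $L_0$ has the numerals, pairing, the two projections, and a symbol for each function primitive recursive in $F$. Functions take the value $0$ on unsuitable arguments. The relations of $L_0$ are equality, ``is a numeral'', ``is an ordinal'', $|x|<|y|$, and $\App$. Here $\App(f,k,x,y)$ holds if $f=[g,\gamma]$, the numeral $k$ codes a sequence $(s_1,\dots,s_p)$, and
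\[
y=(gE_{s_1})(\cdots((gE_{s_p})x)\cdots),\qquad|y|<\gamma .
\]
This does not depend on the representative $g$. Each $a\in\cA$ acts as an embedding of the $L_0$-structure of objects.

Let $\rho_k(a,x,y)$ enumerate the quantifier-free $L_0$-formulas in three variables. Define
\[
R(v,y)\ :\Leftrightarrow\ |y|<|v|,\ \text{ and }v=\la\la k,a\ra,x\ra\text{ for some }k,a,x\text{ with }\rho_k(a,x,y).
\]
The action of $P$ preserves $R$.

The language $L_1$ has in addition the symbol $R$ and function symbols $E,\cp,\bx$. For $g\in P$, the $L_1$-structure $\cO_g$ on the objects interprets them by
\[
E(s,x)=(gE_s)x,\qquad\cp(s)=\crit(gE_s),\qquad\bx(\gamma)=[g,\gamma].
\]
An argument $s$ which does not code a finite subset of $X$ is read as $\emptyset$, and $\bx(x)=0$ if $x$ is not an ordinal. Write $q^g$ for the value of a term $q$ in $\cO_g$. For $a\in P$ we have
\begin{equation}\label{eq:equiv}
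a\,(q^g(x_1,\dots,x_l))=q^{a\circ g}(ax_1,\dots,ax_l).
\end{equation}

\subsection{The theory $K$ and its models}

Add a predicate $S$ and constants $\mathsf a_1,\mathsf a_2,\dots$ to $L_1$. List all closed terms as $q_1,q_2,\dots$, in such a way that $\mathsf a_k$ occurs in $q_l$ only if $k<l$. The universal theory $K$ has the following axioms.
\begin{description}
\item[(K0)] Every universal $L_1$-sentence which $\mathsf B$ proves to hold in all $\cO_g$.
\item[(K1)] $S(\mathsf a_l)\land(\mathsf a_l=q_l\lor R(q_l,\mathsf a_l))$, for each $l$.
\item[(K2)] $S(v)\land S(y)\to\neg R(v,y)$.
\item[(K3)] $S(v)\to S(E(s,v))$.
\end{description}

\begin{lemma}\label{lem:model}
If $K$ is consistent, then there is a model of $\ZF$ with a function $F$ such that $\forall n\,h^F(n)=0$, and such that the order $X$ decoded from $F$ is a well-order satisfying $I(X+m+1)$.
\end{lemma}

\begin{proof}
Let $Y$ be a model of $K$ in which every element is the value of a closed term. By (K1) and (K2),
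\begin{equation}\label{eq:kernel}
S(v)\leftrightarrow\neg\exists y\,(R(v,y)\land S(y)).
\end{equation}
Let $L=L_0\cup\{S\}$. For $s$ in $Y$, write $E_s$ for the map $E(s,\cdot)$. It preserves $S$ by (K3), and hence $\neg S$ by \eqref{eq:kernel}. So it is an $L$-embedding.

Put $c_0=\cp(\emptyset)$ and $c_{n+1}=E_\emptyset(c_n)$. In $\cO_g$ the term $c_n$ denotes $g(u_{n+1})$, so $E_s(c_n)=c_{n+1}$ for all $s$. For an ordinal $\gamma$ of $Y$ let $Y(\gamma)=\{x:|x|<|\gamma|\}$. This is an $L$-substructure. Put $Y_n=Y(c_n)$. Induction on $l$ and on terms shows that $Y=\bigcup_nY_n$.

\smallskip
\emph{Step 1: representing formulas.} Define $x\ein t$ by $|x|<|t|\land S(\la t,x\ra)$. For quantifier-free $\rho$ in $L_0$, let $[\rho,a]_n=\la k,\la c_n,a\ra\ra$, where $\rho_k$ is $\rho$ with the second projection applied to its first argument. If $a\in Y_n$, then \eqref{eq:kernel} gives
\begin{equation}\label{eq:basic}
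x\ein[\rho,a]_n\ \Leftrightarrow\ x\in Y_n\ \land\ \neg\exists y\in Y_n\,(S(y)\land\rho(a,x,y)).
\end{equation}

We claim that for each $L$-formula $\psi(\vec x)$ there is a term $t_\psi$, built from variables and numerals by pairing, with the following property. Put $t_{\psi,n}=t_\psi(c_n,c_{n+1},\dots)$. Then $t_{\psi,n}\notin Y_n$, and for all $n$ and $\vec x\in Y_n$,
\[
Y_n\models\psi(\vec x)\ \Leftrightarrow\ \la\vec x\ra\ein t_{\psi,n}.
\]
Here tuples are coded by iterated pairs. Note that $S(0)$ holds by \eqref{eq:kernel}. For a negated atomic $L_0$-formula apply \eqref{eq:basic}, letting $\rho$ express the atomic formula. For $\neg S(\tau(\vec x))$ let $\rho$ express $y=\tau(\vec x)$.

Up to equivalence, every formula is obtained from these by the operation $\neg\exists z(\psi\lor\psi')$. For that operation let $t=t_{\psi,n}$ and $t'=t_{\psi',n}$, and take $[\rho,\la c_n,t,t'\ra]_{n+p}$ with $p$ large and independent of $n$. The formula $\rho$ says that $y$ is $\la t,\la\vec x,z\ra\ra$ or $\la t',\la\vec x,z\ra\ra$, with $|z|<|c_n|$. It is quantifier-free because $z$ can be recovered from $y$ by projections. This proves the claim.

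\smallskip
\emph{Step 2: elementarity and separation.} Since $E_s(t_{\psi,n})=t_{\psi,n+1}$, each $E_s:Y_n\to Y_{n+1}$ is $L$-elementary. As $E_\emptyset$ is the identity on $Y_0$, we get $Y_0\prec Y_1$. Absoluteness of a formula between $Y_n$ and $Y_{n+1}$ is a statement about $c_n,c_{n+1}$ in $Y_{n+2}$. So $E_\emptyset$ carries it from $n$ to $n+1$. Hence $Y_n\prec Y$, and every $E_s:Y\to Y$ is $L$-elementary. We obtain:
\begin{description}
\item[(Sep)] Every subset of some $Y_n$ which is $L$-definable in $Y$ with parameters is the set of $\varepsilon$-members of an object.
\end{description}
Indeed, let the set be defined by $\psi(x,b)$, and increase $n$ so that $b\in Y_n$. Put $t=t_{\neg\psi,n}$. Use $[\rho,\la c_n,t,b\ra]_p$ for large $p$, where $\rho$ says that $|x|\ge|c_n|$ or $y=\la t,\la x,b\ra\ra$.

\smallskip
\emph{Step 3: a model of $\ZF$.} Call $x$ \emph{well-founded} if there is no $t$ with $x\ein t$ such that every $z\ein t$ has an $\varepsilon$-member $z'\ein t$. A \emph{bisimulation} is a relation such that, for any two related objects, each $\varepsilon$-member of either one is related to an $\varepsilon$-member of the other. Write $x\sim y$ if $\la x,y\ra\ein t$ for some $t$ whose $\varepsilon$-members form a bisimulation.

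Each $Y_n$ is $\varepsilon$-transitive, so (Sep) has the following consequences. An object is well-founded iff all its $\varepsilon$-members are. On well-founded objects, $\varepsilon$-induction holds for all $L$-formulas. The relation $\sim$ is the largest definable bisimulation, and in particular an equivalence relation.

Let $M$ consist of the $\sim$-classes $[x]$ of well-founded objects, with $[x]\in[y]$ iff $x\sim z$ for some $z\ein y$. Then $M$ satisfies extensionality and foundation. By (Sep), every subclass of an element of $M$ which is $L$-definable in $Y$ is an element of $M$. Each $E_s$ induces an elementary map $\bar E_s:M\to M$.

For an ordinal $\gamma$ of $Y$, let $H(\gamma)\in M$ be the class of an object whose $\varepsilon$-members are the well-founded elements of $Y(\gamma)$. This set is transitive, and $\bar E_s(H(\gamma))=H(E_s\gamma)$. The set $H(c_0)$ is nonempty because $Y_0\prec Y$. Lemma~\ref{lem:Z}, applied to $\bar E_\emptyset$ and $H(c_0)$, gives $M\models\ZF$.

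\smallskip
\emph{Step 4: the natural numbers of $M$.} For a numeral $k$ of $Y$ put $\gamma_k=\cp(\{\xi_{k+1}\})$. On each $Y_n$, the map $(s,x)\mapsto E_s(x)$ is $L$-definable by means of $\App$ and the parameter $\bx(c_{n+1})$. So is $k\mapsto\gamma_k$, because $\gamma_k$ is the ordinal which $E_{\{\xi_{k+1}\}}$ sends to $c_0$.

For $k<k'$ and $s=\{\xi_{k+1},\xi_{k'+1}\}$, the map $\bar E_s$ fixes the members of $H(\gamma_k)$. Its iterates send this set to $H(\gamma_{k'}),H(c_0),H(c_1),\dots$. By Lemma~\ref{lem:Z} there are ordinals $\lambda_k$ of $M$ such that $H(\gamma_k)=V_{\lambda_k}\prec M$, and $\lambda_k<\lambda_{k'}$. Since $\bar E_s$ also preserves the satisfaction relation of $M$, we have $M\models V_{\lambda_k}\prec V_{\lambda_{k'}}$.

The $\lambda_k$ form a set of ordinals of $M$. This set has no maximum, and each of its elements except the first has an immediate predecessor in it. So it has type $\omega$ in $M$, and we may identify the numerals of $Y$ with $\omega^M$. In particular induction on numerals holds for all $L$-formulas. The function symbols of $L_0$ become functions in $M$ which obey their recursion equations. This gives $F\in M$ with $\forall n\,h^F(n)=0$. Moreover $M$ contains the family $\la\bar E_s\res H(c_0)\ra_s$, and regards each of its members as elementary.

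\smallskip
\emph{Step 5: an iterable embedding.} Put $m'=m+1$. For $s\subseteq w$, write $\iota_s=\iota_w\circ p$, where $p$ is a word in $j_1,\dots,j_{|w|}$. Let $\pi_{s,w}$ be the word obtained from $p$ by replacing each $j_t$ with $E_{w[t]}$. The following hold in every $\cO_g$, with $g$ applied to each letter.
\begin{enumerate}
\item[(i)] Let $1\le t\le k+1$. On objects of rank $<\gamma_k$, the action of $E_{w[t]}$ is the same for all $w\supseteq\{\xi_1,\dots,\xi_{k+2}\}$. It sends $\gamma_k$ to $\gamma_{k+1}$.
\item[(ii)] Let $k=|s|+m'$. On objects of rank $<\gamma_k$, the action of $\pi_{s,w}$ is the same for all $w\supseteq s\cup\{\xi_1,\dots,\xi_{k+1}\}$. It sends $\gamma_k$ to $c_{m'}$.
\item[(iii)] If $s'\subseteq w$ is $s$ with one new point, lying above exactly $r$ points of $s$, then $\pi_{s,w}$ acts as $\pi_{s',w}\circ E_{w[r+1]}$.
\item[(iv)] $E_w\cdot E_{w[t]}=E_{w[t+1]}$ for $1\le t\le|w|$.
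\end{enumerate}
Items (iii) and (iv) follow from $j_rj_t=j_{t+1}$ $(r\le t)$. The values in (i) and (ii) come from $\gamma_k=\iota_w(\kappa_{k+1})$ and $\iota_s(\kappa_{|s|+m'+1})=u_{m'+1}$. For the independence of $w$, add one point to $w$ and take $w'$ and $B$ as in Lemma~\ref{lem:frame}(4). Then
\[
E_{w[t]}\circ B=B\circ E_{w'[t]},\qquad\pi_{s,w'}=\pi_{s,w}\circ B,
\]
and $\crit B$ exceeds $\gamma_{k+1}$ in case (i) and $\gamma_k$ in case (ii). These facts are expressed by universal sentences, using $\App$ for the action of words. So they hold in $Y$.

By (i), for each $r$ the maps $\bar E_{w[r+1]}\res V_{\lambda_k}$ with $k\ge r$ and $w$ large cohere. In $M$ their union is an elementary $e^{(r)}:V_\lambda\to V_\lambda$, where $\lambda=\sup_k\lambda_k$. The embedding $e=e^{(0)}$ has critical sequence $(\lambda_k)$.

The set $e^{(r)}\res V_{\lambda_k}$ is defined in $Y$ through $\App$ from the parameters $\bx(c_1)$, $w[r+1]$ and $\gamma_k$, for any large $w$. Apply $E_w$ to these parameters. By (iv), the image box acts at the index $w[r+1]$ as $E_{w[r+2]}$ on $Y_0$. Therefore
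\[
e(e^{(r)}\res V_{\lambda_k})=e^{(r+1)}\res V_{\lambda_{k+1}},
\]
and $e^{(r)}$ is the right power $e_r$.

Finally let $k=|s|+m'$, and consider the final segments of the word $\pi_{s,w}$ for large $w$. By (ii), each of them sends $\gamma_k$ to an ordinal $\le c_{m'}$. Induction on their length shows that each is total on $Y(\gamma_k)$, in the sense of $\App$ with the box $\bx(c_{m'})$. The same induction shows that each preserves well-foundedness, $\sim$, membership in $M$, and being an ordinal of $M$.

So $\pi_{s,w}$ induces an increasing map from $\lambda_{|s|+m'}$ into the ordinals of $H(c_{m'})$. By (ii) and (iii), these maps form a family in $M$ which commutes with the insertion maps $e_r$. This family embeds $\ell_e(X+m')$ into the ordinals of $M$. In particular $X$ is a well-order in $M$.
\end{proof}

\subsection{The Main Lemma and its consequences}

\begin{definition}\label{df:sol}
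Let $n,r\in\omega$. A sequence $(y_1,\dots,y_l)$ of objects is \emph{legal for $g\in P$} if, for each $k\le l$,
\[
y_k=v_k\ \text{ or }\ R(v_k,y_k),\qquad\text{where }v_k=q_k^g(y_1,\dots,y_{k-1}).
\]
A \emph{conflict} is an edge $R(ay_k,a'y_{k'})$, where $a$ and $a'$ are words of length at most $r$ in the letters $gE_s$. An \emph{$(n,r)$-solution} is a $g\in P$ together with a legal sequence of length $n$ which has no conflict.
\end{definition}

\begin{mlemma}\label{ml}
Suppose that each of $q_1,\dots,q_n$ has at most $r$ occurrences of the symbols $E$ and $\cp$. Then there is an $N$ such that $\mathsf B+\WO(\ell(1+X+N))$ proves the existence of an $(n,r)$-solution.
\end{mlemma}

We prove this in Section~\ref{sec:main}. The theorems follow from it.

\begin{proof}[Proof of Theorem~\ref{th:cons}]
By Corollary~\ref{cor:ZF} and Lemma~\ref{lem:model}, $K$ is inconsistent. By Herbrand's theorem, a finite set of closed instances of its axioms is unsatisfiable. Choose $n$ so that these involve only $\mathsf a_1,\dots,\mathsf a_n$. Choose $r$ as in the Main Lemma, and at least as large as the number of instances of (K3).

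Argue in $\mathsf B$, and suppose that there is an $(n,r)$-solution. Interpret $L_1$ by $\cO_g$ and $\mathsf a_k$ by $y_k$. Let $S$ be the closure of $\{y_1,\dots,y_n\}$ under the given instances of (K3). Then all the given instances are true, which is impossible.

So $\mathsf B+\WO(\ell(1+X+N))$ is inconsistent. This is the assertion, since $1+X\cong X$ for an infinite well-order $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:ord}]
We identify well-orders with their types. For $\beta<\alpha$, the order $\ell(\beta)$ is an initial segment of $\ell(\alpha)$, and $\ell(\alpha)$ is the union of these segments. By Lemma~\ref{lem:wf}, $T_\alpha\vdash\WO(\ell(\beta))$ for all $\beta<\alpha$.

Let $T_\alpha$ prove a $\Pi^1_1$-sentence $\psi$. The axioms used concern initial segments of type at most $\delta+m$, for some nonzero limit $\delta<\alpha$ and some $m$. Let $\chi(X)$ be the arithmetical formula saying that each of these finitely many segments is an initial segment of $X$, or consists of $X$ followed by at most $m$ points in a linear order. Apply Theorem~\ref{th:cons} to $\chi(X)\to\psi$, and let $X$ be the segment of type $\delta$. We find that $\psi$ is provable in $\ACA$ from true arithmetical sentences and $\WO(\ell(\delta+N))$. Since $\delta+N<\alpha$, the sentence $\psi$ is true.

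Write $\varepsilon(\beta)$ for the least $\varepsilon$-number above $\beta$. We use the classical bound obtained by cut elimination and boundedness in $\omega$-logic (see \cite{RathjenRealm}). If $\WO(\prec)$ is provable in $\ACA$ from true arithmetical sentences and $\WO(\prec')$, for a recursive well-order $\prec'$ of type $\beta$, then $\prec$ has type $<\varepsilon(\beta)$. Hence each provable well-order of $T_\alpha$ has type $<\varepsilon(\ell(\beta'))$ for some $\beta'<\alpha$.

For $\beta<\alpha$, the theory $T_\alpha$ also proves the well-foundedness of the usual notation system for $\varepsilon(\ell(\beta))$. So $\varepsilon(\ell(\beta))<\varepsilon(\ell(\beta'))$ for some $\beta'<\alpha$, and therefore $\varepsilon(\ell(\beta))\le\ell(\beta')$. Thus
\[
|T_\alpha|=\sup_{\beta<\alpha}\ell(\beta)=\ell(\alpha).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:wop}]
Assume (2). By Lemma~\ref{lem:wf}, $\LS$ holds in an $\omega$-model, so it is true. A descending sequence $Z$ in $\ell(X)$ would contradict Lemma~\ref{lem:wf} inside an $\omega$-model of $\ZFC+I(X)$ containing $Z$.

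For the converse, let $U(X,Z)$ be the Kleene--Brouwer order of the tree whose branches give models as in (2). Let $\varphi(X',Z')$ be the arithmetical formula which denies that $Z'$ codes a pair $(X,Z)$ with $X'=X+U(X,Z)+\omega$.

Argue in $\ZFC$, and suppose that $X'$ is a well-order of this form with $I(X'+1)$. Lemma~\ref{lem:refl}, applied to $(V_\lambda,e)$, gives a transitive model of $\ZFC+I(X')$ containing $X$ and $Z$. It satisfies $I(X)$. A countable elementary submodel shows that $U(X,Z)$ is ill-founded, a contradiction. So $\ZFC$ proves that $I(X'+1)$ implies $\varphi(X',Z')$.

By Theorem~\ref{th:cons}, (1) implies $\varphi(X',Z')$ for all well-orders $X'$ of limit type. Hence, for every well-order $X$ and every $Z$, the order $U(X,Z)$ is ill-founded. This is (2).
\end{proof}

\section{Proof of Main Lemma}\label{sec:main}

We argue in $\mathsf B$. Define
\[
N_n=r+1,\qquad N_l=2N_{l+1}+r+1\quad(l<n),\qquad N=N_0+3 .
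\]

For $a,b\in\cA$ and $y\in\Gamma$, write $a=_yb$ if $(ga)(z)=(gb)(z)$ for all $g\in P$ and all $z<g(y)$. This is an equivalence relation, and it becomes weaker as $y$ decreases. It implies $ga=_{g(y)}gb$, and hence $ga=_ygb$. Moreover
\begin{equation}\label{eq:fix}
a(y)\le\crit c\ \Longrightarrow\ ca=_ya .
\end{equation}
Indeed, for $z<y$ both $z$ and $a(z)$ are fixed by $c$, so $(ca)(z)=(ca)(c(z))=c(a(z))=a(z)$. The hypothesis of \eqref{eq:fix} is preserved by every $g$, so the same computation applies after $g$.

\begin{definition}
A \emph{scale} is a pair $\sigma=(u,d)\in\Gamma\times\cA$.
\begin{enumerate}
\item An ordinal $y$ is \emph{good at $\sigma$} if there are $h,b\in\cA$ with
\[
y<\crit h,\quad h(\crit h)=u,\quad b(y)<u,\quad hb=_yd,\quad h(u)\le d(y).
\]
In particular $y<u$.
\item A \emph{link from $(u,d)$ to $(u',d')$ below $y$} is a $\chi\in\cA$ with
\[
\crit\chi=u,\quad\chi(u)=u',\quad\chi d=_yd'.
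\]
\end{enumerate}
\end{definition}

\begin{definition}
A \emph{position} is a triple $p=(g,i,\vec y)$, where $g\in P$, $i\ge3$, and $\vec y=(y_1,\dots,y_l)$ is legal for $g$, with $l\le n$. Its \emph{scale} and its \emph{top} are
\[
\sigma^g_i=(g(u_i),gD_i),\qquad o(p)=g(u_{i+N_l}).
\]
If $l<n$, its \emph{query} is $q^g_{l+1}(\vec y)$, and its \emph{next top} is $o'(p)=g(u_{i+N_{l+1}})$. The following two notions are defined by a simultaneous finitary induction.
\begin{enumerate}
\item A position is \emph{sound} if each $y_k$ is held at its scale.
\item An object $v$ is \emph{held at} $\sigma=(u,d)$ if every ordinal in $\supp v$ is good at $\sigma$ and, unless $\supp v=\emptyset$, there is a sound position $p$ such that:
\begin{itemize}
\item the query of $p$ is $v$;
\item $o'(p)\le d(|v|)$;
\item there is a link from $\sigma$ to the scale of $p$ below $|v|$.
\end{itemize}
We say that $p$ is \emph{stored for} $v$.
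\end{enumerate}
\end{definition}

An $a\in P$ acts on scales componentwise, and on positions by $a(g,i,\vec y)=(a\circ g,i,a\vec y)$. By \eqref{eq:equiv} and induction on the definition, \emph{all the notions just defined are preserved by this action}. We use this repeatedly.

\begin{lemma}[Raising]\label{lem:raise}
If $v$ is held at $\sigma^g_i$, then $v$ and $(gE_s)v$ are held at $\sigma^g_{i+1}$, for every $s$. The same is true of good ordinals. In particular, if $(g,i,\vec y)$ is sound, then so is $(g,i+1,\vec y)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:frame}, both $gE_s$ and $gJ_i$ send $\sigma^g_i$ to $\sigma^g_{i+1}$. The latter has critical point $g(u_i)$, so it fixes every object whose support is good at $\sigma^g_i$.
\end{proof}

\begin{lemma}[Transfer]\label{lem:transfer}
Let $\chi$ be a link from $(u,d)$ to $(u',d')$ below $y$. If $v$ is held at $(u,d)$ and $|v|<y$, then $v$ is held at $(u',d')$.
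\end{lemma}

\begin{proof}
We have $|v|<u=\crit\chi$, so $v=\chi v$ is held at $(u',\chi d)$. For $z\le|v|$ we have $z<y$, and hence
\[
(\chi d)(z)=d'(z),\qquad\chi d=_zd'.
\]
So the ordinals in $\supp v$ are good at $(u',d')$, with the same witnesses. The bound on the next top of the stored position is unchanged. If $\chi'$ is the link to its scale, then $\chi'd'=_{|v|}\chi'(\chi d)$, so $\chi'$ remains a link.
\end{proof}

\begin{lemma}[Storing]\label{lem:store}
Let $p=(g,i,y_1,\dots,y_l)$ be a sound position with query $v$. Suppose that every ordinal in $\supp v$ is good at $\sigma^g_i$. Then $v$ is held at $\sigma^g_{i'}$, where $i'=i+N_{l+1}$.
\end{lemma}

\begin{proof}
Write $\sigma^g_i=(u,d)$ and $\sigma^g_{i'}=(u',d')$, so that $o'(p)=u'$. The support of $v$ is good at $(u',d')$ by Lemma~\ref{lem:raise}. We may assume that it is nonempty. Let $y=|v|$, and let $h,b$ witness that $y$ is good at $(u,d)$.

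The word $\mu=gJ_{i'-1}\circ\dots\circ gJ_i$ sends $(u,d)$ to $(u',d')$. Its letters have critical points $\ge u$. So it fixes the ordinals below $u$, and $\mu b=_yb$ by repeated use of \eqref{eq:fix}. Put $k=\mu h$. Since $\crit h<u$, we have
\[
\crit k=\crit h>y,\qquad k(\crit h)=\mu(h(\crit h))=u'.
\]

We store the position $kp$. It is sound, and its query is $kv=v$. Its next top is
\[
k(u')=(\mu h)(\mu(u))=\mu(h(u))\le\mu(d(y))=d'(y).
\]
Its scale is $(k(u),kd)$. We check that $\chi=kh$ is a link from $(u',d')$ to this scale below $y$. First,
\[
\crit\chi=k(\crit h)=u',\qquad\chi(u')=(kh)(k(\crit h))=k(u).
\]
Next, $d'=\mu d=_y\mu(hb)=k(\mu b)=_ykb$. Therefore
\[
\chi d'=_y(kh)(kb)=k(hb)=_ykd .\qedhere
\]
\end{proof}

\begin{lemma}[Making a critical point good]\label{lem:jump}
Let $g\in P$, $i\ge3$ and $s\subseteq X$. There is an $a\in\cA$ with $\crit a>g(u_i)$ such that, for $g'=a\circ g$, the ordinal $\crit(g'E_s)$ is good at $\sigma^{g'}_i$ and
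\[
g'(u_{i+t})=g(u_{i+t+1})\qquad(t\ge1).
\]
\end{lemma}

\begin{proof}
Put $y=\crit E_s$, so that $\min\Gamma<y\le u_1$. There is a $C\in\cA$ with critical sequence $y,u_i,u_{i+1},\dots$. To see this, start from $J_1$ if $s=\emptyset$, and from $J_1E_{\{\min s\}}$ otherwise. Either element has critical sequence $y,u_2,u_3,\dots$. Then apply $J_2$ to it $i-2$ times.

The element $c=D_iC$ has critical sequence $D_i(y),u_{i+1},u_{i+2},\dots$, and $D_i(y)>u_i$. We claim that $y$ is good at $(u_i,cD_i)$, with witnesses $h=J_{i-1}$ and $b=D_{i-1}$. We have
\[
y<u_{i-1}=\crit h,\qquad h(u_{i-1})=u_i,\qquad b(y)<b(u_{i-1})=u_i .
\]
By \eqref{eq:fix}, $hb=D_i=_ycD_i$. Finally, $c$ fixes $y$, so
\[
(cD_i)(y)=c(D_i(y))=u_{i+1}=h(u_i).
\]
Now apply $g$ and put $a=gc$. The word $a\circ g$ acts as $g\circ c$, which gives both assertions.
\end{proof}

\begin{lemma}\label{lem:secure}
Let $(g,i,y_1,\dots,y_l)$ be sound, with $l<n$. Then there is a sound position $(g',i',y_1,\dots,y_l)$ such that the support of its query is good at its scale, and
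\[
g'(u_{i'+t})\le g(u_{i+t+r})\qquad(t\ge1).
\]
\end{lemma}

\begin{proof}
Go through the subterms of $q_{l+1}$ from the inside out, keeping the supports of the values already computed good. The supports of the $y_k$ are good by soundness. The functions of $L_0$ and the function $\bx$ add nothing to supports.

At an occurrence of $E$, increase $i$ by one and use Lemma~\ref{lem:raise}. At an occurrence of $\cp$, apply the element $a$ of Lemma~\ref{lem:jump} to the position. It fixes the $y_k$ and the values already computed, and by \eqref{eq:equiv} these are still the values of the same subterms. Each of these at most $r$ steps raises the index in the displayed bound by one.
\end{proof}

The position $p_0=(\mathrm{id},3,\emptyset)$, with the empty word and the empty sequence, is sound. Its top is $u_N$, which lies in $\ell(1+X+N)$. Soundness is arithmetical. So by $\WO(\ell(1+X+N))$ there is a sound position $p=(g,i,y_1,\dots,y_l)$ whose top is least. We show that it gives an $(n,r)$-solution. Otherwise one of the following two cases occurs.

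\medskip\noindent
\textbf{M1.} $l<n$.

Take $(g',i',\vec y)$ from Lemma~\ref{lem:secure}, and let $v$ be its query. By Lemmas~\ref{lem:raise} and~\ref{lem:store}, the position
\[
p'=(g',\,i'+N_{l+1},\,y_1,\dots,y_l,v)
\]
is sound. Its top satisfies
\[
o(p')=g'(u_{i'+2N_{l+1}})\le g(u_{i+2N_{l+1}+r})<g(u_{i+N_l})=o(p).
\]
This contradicts the choice of $p$.

\medskip\noindent
\textbf{M2.} $l=n$, and there is a conflict $R(v,v')$.

By Lemma~\ref{lem:raise}, both $v$ and $v'$ are held at $\sigma^g_{i+r}=(u,d)$. Since $|v'|<|v|$, the support of $v$ is nonempty. So there is a position $\bar p=(\bar g,\bar\imath,\vec z)$ stored for $v$, with a link from $(u,d)$ to its scale below $|v|$. By Lemma~\ref{lem:transfer}, $v'$ is held at the scale of $\bar p$.

The query of $\bar p$ is $v$, and $R(v,v')$ holds. Hence $p'=(\bar g,\bar\imath,\vec z,v')$ is a sound position. Its top satisfies
\[
o(p')=o'(\bar p)\le d(|v|)<d(u)=g(u_{i+r+1})=o(p).
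\]
This again contradicts the choice of $p$.

\medskip
The Main Lemma~\ref{ml} is proved, and with it Theorems~\ref{th:cons}, \ref{th:ord} and~\ref{th:wop}.\hfill$\Box$

\end{document}
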